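\documentclass[11pt]{article}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathcal C}
\newcommand{\eps}{\varepsilon}

\title{Upper and lower bounds for incidences with $k$-intersecting curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Pach and Sharir proved that $n$ points and $n$ curves, any two of which meet at most $k$ times, determine $O_k(n^{(3k+1)/(2k+1)})$ incidences. Suk and Zhou recently replaced $O$ by $o$ when a certain local configuration is forbidden. We show that for every $k\ge2$ the exponent itself can be lowered, with nothing forbidden. For $k=2$ and curves without tangencies we prove the bound $O_\eps(n^{4/3+\eps})$, which is optimal up to $\eps$ and also applies to circles. The exponent $4/3$ does not persist for large $k$: we construct arrangements whose exponent tends to $3/2$ as $k\to\infty$.
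\end{abstract}

\section{Introduction}

For a set $P$ of points and a family $\C$ of curves in the plane, $I(P,\C)$ counts the \emph{incidences}, that is, the pairs $(p,\gamma)\in P\times\C$ with $p\in\gamma$. Szemer\'edi and Trotter \cite{ST} proved that $m$ points and $n$ lines have $O(m^{2/3}n^{2/3}+m+n)$ incidences, and examples on the integer grid attain this bound. Sz\'ekely \cite{Sz} found a proof that uses only the crossing lemma and the fact that two lines meet at most once. Pach and Sharir carried it over to \emph{$k$-intersecting} families, in which any two curves have at most $k$ common points.

\begin{theorem}[Pach--Sharir, \cite{PS}]\label{PS}
Any $n$ points and $n$ simple $k$-intersecting curves determine $O_k\big(n^{\frac{3k+1}{2k+1}}\big)$ incidences.
\end{theorem}

Extending a theorem of Solymosi \cite{Sol} about lines, Suk and Zhou \cite{SZ1} improved this to $o(n^{(3k+1)/(2k+1)})$ under the following hypothesis, for a fixed $s>k+1$:
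\begin{itemize}
\item[$(*)$] no $s$ points of $P$ have all their $(k+1)$-subsets on distinct curves of $\C$.
\end{itemize}
They asked whether the gain can be made polynomial, and what the true exponent is for $k\ge2$. In their later paper \cite{SZ2}, the tightness of Theorem~\ref{PS} is listed as open for $k\ge2$, and the best lower bound is $\Omega(n^{4/3})$. Our first result gives a polynomial gain and removes the hypothesis.

\begin{theorem}\label{main}
For every $k\ge2$ there is $c_k>0$ such that any set $P$ of $n$ points and any family $\C$ of $n$ simple $k$-intersecting curves satisfy
\[
I(P,\C)=O_k\Big(n^{\frac{3k+1}{2k+1}-c_k}\Big).
\]
\end{theorem}

Earlier improvements of the exponent, for special families, came from cutting curves into pseudo-segments. For $n$ points and $n$ circles this gave $O(n^{15/11})$ \cite{AS,ANP,MT,JJMT}, and Chan and Zheng \cite{CZ} recently reached $n^{61/45+o(1)}$. For general pseudo-circles it gives $O(m^{2/3}n^{2/3}+m+n^{3/2})$ \cite{JJMT,SZ2}, which does not beat Theorem~\ref{PS} when $m=n$. We determine the exponent in both cases. Say that a family has \emph{no tangencies} if any two of its curves cross at each of their common points.

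\begin{theorem}\label{two}
Let $\eps>0$, let $P$ be a set of $m$ points, and let $\C$ be a family of $n$ simple $2$-intersecting curves with no tangencies. Then
\[
I(P,\C)=O_\eps\Big((mn)^\eps\big(m^{2/3}n^{2/3}+m^{1/3}n+m\big)\Big).
\]
\end{theorem}

For $m\ge n$ this is the Szemer\'edi--Trotter bound, up to the factor $(mn)^\eps$. Circles that touch at a point have no other common point, and they can be redrawn locally so that they cross there and once more nearby. No incidence is lost. In the other direction, an inversion turns lines into circles. Hence we obtain the following.

\begin{corollary}
The maximum number of incidences between $n$ points and $n$ circles in the plane is $n^{4/3+o(1)}$.
\end{corollary}

One might now expect the exponent $4/3$ for every $k$. This is false, even under $(*)$.

\begin{theorem}\label{lower}
There is an absolute constant $C$ such that for every sufficiently large $k$ and every $n\ge n_0(k)$, some set $P$ of $n$ points and some family $\C$ of $n$ simple $k$-intersecting curves satisfy
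\[
I(P,\C)\ge n^{\frac32-C\sqrt{\frac{\log\log k}{\log k}}}.
\]
Moreover, $(*)$ holds for every $s>k+1$.
\end{theorem}

So the limit $3/2$ of the Pach--Sharir exponents is correct. By contrast, Sharir and Zahl \cite{ShZ} showed that the exponent for algebraic curves of any fixed degree is below $7/5$. We do not improve the theorem of Suk and Zhou for $k=1$.

Section~\ref{sec:color} proves a coloring theorem for curves, from which Section~\ref{sec:main} derives Theorem~\ref{main}. Theorems~\ref{two} and~\ref{lower} are proved in Sections~\ref{sec:two} and~\ref{sec:lower}, and Section~\ref{sec:end} lists what remains open. Logarithms are in base $2$, and we omit inessential floors. We open each closed curve at a point, so that all curves are arcs. We may assume that the arcs are polygonal, and that no end lies in $P$ or on another arc.

\section{A coloring theorem for $k$-intersecting curves}\label{sec:color}

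Arcs are in \emph{general position} if there are no tangencies and no three share a point. To \emph{cut} at a point is to delete a tiny neighborhood of it from all arcs through it. The resulting arcs are called \emph{pieces}.

If lines crossing a square are colored by direction with $\tau$ colors, then typically only a $\tau^{-2}$ fraction of the crossings is monochromatic, whereas a random coloring leaves a $\tau^{-1}$ fraction. After some cutting, $k$-intersecting curves behave like lines in this respect.

\begin{theorem}\label{color}
For all $k\ge1$ and $\eps>0$ there is $C\ge1$ such that the following holds for every $\tau\ge1$. Any $k$-intersecting family of $n$ arcs in general position with $X$ crossings can be cut into at most $C\tau^Cn$ pieces, and the pieces can be colored with at most $\tau$ colors, so that at most $C(X/\tau^{2-\eps}+\tau^Cn)$ crossings are monochromatic.
\end{theorem}

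We use three known results. In the first, a region is a subgraph induced by a set of edges, and a boundary vertex is a vertex lying in more than one region.

\begin{theorem}[Klein--Mozes--Sommer, \cite{KMS}]\label{kms}
Let $r_0\le r\le v$, where $r_0$ is an absolute constant. The edges of a plane triangulation with $v$ vertices can be covered by $O(v/r)$ regions, each with $O(r)$ vertices and $O(\sqrt r)$ boundary vertices, so that the boundary vertices of each region lie on $O(1)$ of its faces.
\end{theorem}

\begin{theorem}[Keszegh--P\'alv\"olgyi, \cite{KP}]\label{kp}
Among $n$ $k$-intersecting arcs, no three through a point, there are $O_k(n^{2-1/(k+3)})$ pairs whose only common point is a tangency.
\end{theorem}

\begin{theorem}[Suk--Zeng, \cite{SZe}]\label{sze}
A sequence of $n>(t-1)^2$ distinct numbers has $t$ successive blocks, each a subsequence of size $\Omega(n/t^2)$, such that the sequences formed by one term from each block are all increasing or all decreasing.
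\end{theorem}

The \emph{faces} of a family of arcs are the components of the complement of their union. The family is \emph{grounded} if all ends lie on the boundary of one face. We can then extend the arcs inside that face, without new crossings, and view them as curves in a disk with ends on its boundary. Two such arcs \emph{interleave} if their ends alternate. This happens exactly when they cross an odd number of times.

\begin{lemma}\label{path}
In a $k$-intersecting family of $N$ arcs without tangencies, any two faces can be joined by a path that avoids the common points and crosses the arcs $O_k(N)$ times.
\end{lemma}

\begin{proof}
Call two arcs adjacent if they meet or appear on a common face. Take a shortest sequence $\gamma_1,\dots,\gamma_\ell$ of successively adjacent arcs leading from one face to the other. By minimality, each arc meets at most three of the $\gamma_i$. Walk closely alongside $\gamma_1$, pass to $\gamma_2$ around a common point or through a common face, and so on. Each arc is crossed $O(k)$ times.
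\end{proof}

The next lemma is a variant of the decompositions in \cite{SZ1,SZ2}.

\begin{lemma}\label{part}
Let $\C$ be a $k$-intersecting family of $n$ arcs in general position with at most $X$ crossings. Suppose that $N$ is sufficiently large and $X\ge\max(nN,N^2)$. Then $\C$ can be cut into pieces, forming $O(X/N^2)$ groups of $O_k(N)$ pieces each, with the following properties. Pieces in different groups are disjoint. In each group, the pieces containing no end of an arc of $\C$ form a grounded family.
\end{lemma}

\begin{proof}
Make the crossings and ends into vertices, and subdivide so that the graph is simple and each arc has at least $N$ vertices. Extend it to a triangulation with $\Theta(X)$ vertices. Apply Theorem~\ref{kms} with $r=N^2$, and cut at all boundary vertices. Each piece lies in a region, to which we assign it, and crossing pieces are assigned to the same region. A region receives $O(N)$ pieces, because at most four pieces end at a boundary vertex and an uncut arc has at least $N$ vertices.

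In each region, the pieces containing no original end have their ends on $O(1)$ of their faces. Join two of these faces by Lemma~\ref{path} and cut these pieces along the path. This merges the two faces and multiplies the number of pieces by $O_k(1)$. After $O(1)$ repetitions one face remains.
\end{proof}

The main step colors a constant fraction of the arrangement.

\begin{lemma}\label{round}
For every $k$ there is $c>0$, and for every $t\ge2$ there is $R=R(k,t)$, such that the following holds. Let $\C$ be a $k$-intersecting family of $n$ arcs in general position with exactly $X\ge Rn$ crossings. We can cut $\C$ into at most $Rn$ pieces and color some of them with $O_k(t)$ colors, so that there are $O_k(X/t^2)$ monochromatic crossings and at most $(1-c)X$ crossings between uncolored pieces.
\end{lemma}

\begin{proof}
We choose a large $s=s(k)$, then a small $\eta=\eta(k,t)$, and then a large $R$. Implicit constants, and the constants $c_1,c_2$, depend on $k$ but not on these choices.

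\medskip\noindent\emph{The scale.} The \emph{length} of a subarc is the number of crossings of $\C$ on it. A \emph{double crossing} is a pair of crossing points of the same two arcs. It spans a subarc of each, and it is \emph{critical} for $N$ if one of these subarcs has length in $[\eta N,N/\eta]$. There are at most $kX/2$ double crossings, and each is critical for at most two of the numbers
\[
\eta^{3i}X/n,\qquad 1\le i\le\lceil k/\eta\rceil .
\]
So one of these numbers, which we call $N$, has at most $\eta X$ critical double crossings. Taking $R$ large makes $N$ as large as we wish.

\medskip\noindent\emph{Two partitions.} Since $N\le\eta^3X/n$ and $X\le kn^2$, Lemma~\ref{part} applies with $sN$ in place of $N$. It gives $O(X/(sN)^2)$ \emph{coarse} groups of $O(sN)$ pieces each. Every coarse piece has length $O(sN)$, which is at most $N/\eta$. Applying the lemma with parameter $N$ to each coarse group splits it into $O(s^2)$ \emph{fine} groups of $O(N)$ pieces each. In all there are $O(X/N^2)$ fine groups and $O(X/N)\le Rn$ fine pieces.

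Call a fine piece a \emph{chord} if it contains no end of a coarse piece. The chords of a fine group are grounded. The other fine pieces number $O(X/(sN))$ and are crossed $O(N)$ times each, and the cuts destroy $O(X/N)$ crossings. So for large $s$, at least $X/2$ crossings are between chords.

\medskip\noindent\emph{Even pairs.} Call two chords an \emph{even pair} if they cross but do not interleave. On each of them, consider the subarc between their first and last crossing. If one of these two subarcs has length at least $\eta N$, the pair yields a critical double crossing. Otherwise call the pair \emph{tight}.

In one fine group, select each chord independently with probability $\pi=1/(4\eta N)$. With probability at least $\pi^2/2$, a given tight pair is selected and its two subarcs meet no other selected chord. In that case take a thin neighborhood of the two subarcs and fill in its holes. Because the chords are grounded, this is a disk that meets each chord of the pair in one arc and misses all other selected chords. The disks of different pairs are disjoint. Inside each disk we can redraw the pair so that it has a single tangency.

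The number of selected chords has second moment $O(\eta^{-2})$. By Theorem~\ref{kp}, the group therefore has
\[
O\big(\pi^{-2}\eta^{-2+1/(k+3)}\big)=O\big(\eta^{1/(k+3)}N^2\big)
\]
tight pairs. For small $\eta$, the total number of even pairs and critical double crossings is thus at most $X/(4kt^2)$. In particular, at least $X/(4k)$ pairs of chords interleave.

\medskip\noindent\emph{Classes.} Call a chord \emph{rich} if it interleaves with at least $c_1N$ chords of its group. For small $c_1$ there are at least $c_1X/N$ rich chords. In each fine group, split the boundary circle into $O(1)$ intervals with fewer than $c_1N$ ends each. A rich chord joins two different intervals, and the rich chords joining two given intervals define a permutation.

While at least $c_2N$ of these chords remain, use Theorem~\ref{sze} to remove a \emph{class} of $t$ blocks, each of size $\Theta(N/t^2)$. Either all pairs of chords from different blocks interleave (a \emph{crossing class}), or none do (a \emph{parallel class}). Each fine group has $O(t)$ classes, and altogether $O(X/t^2)$ pairs of chords share a block. For small $c_2$, at least $c_1X/(2N)$ chords belong to classes.

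There are only $O(X/(sN))$ coarse pieces. So for large $s$ we can find $c_1X/(12N)$ disjoint triples $(f_1,f_2,f_3)$ of chords belonging to classes, each triple appearing in this order along one coarse piece.

\medskip\noindent\emph{The coloring.} Number the classes within each fine group, and the fine groups within each coarse group. For each triple, if the class of $f_1$ is parallel, color $f_1$ with the number of its class. Otherwise color $f_3$ with the pair formed by the numbers of the fine group and the class of $f_1$. This uses $O(s^2t)$ colors. Colored chords are rich, so at least $c_1^2X/24$ crossings involve a colored piece.

Two crossing chords with the same color of the first kind lie in one parallel class. So they share a block or form an even pair. Now suppose that $f_3$ and $g_3$ cross and have the same color of the second kind. They lie in one coarse group, so $f_1$ and $g_1$ lie in one crossing class. Either $f_1$ and $g_1$ share a block, or they cross. If they cross, we get a double crossing that spans $f_2$ and lies within a coarse piece. Its length is between $c_1N$ and $N/\eta$, so it is critical. In total, $O(X/t^2)$ pairs of equally colored chords cross, each at most $k$ times.
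\end{proof}

\begin{proof}[Proof of Theorem \ref{color}]
Apply Lemma~\ref{round} repeatedly to the uncolored pieces, with fresh colors each time. Stop when they have at most $X/t^2$ crossings or the lemma no longer applies, and give them one last color. This takes $O_k(\log t)$ rounds. We obtain at most $R'n$ pieces, at most $b=At\log t$ colors, and at most $AX/t^2+R'n$ monochromatic crossings, where $A=A(k)$ and $R'=R'(k,t)\ge2$.

Fix $t$ so large that $A/t^2\le \min(1,b^{-2+\eps})$. Apply the same procedure inside every color class, and continue for $T=\lfloor\log_b\tau\rfloor$ generations. The result has at most $R'^Tn$ pieces, at most $b^T$ colors, and at most $b^{-(2-\eps)T}X+2R'^Tn$ monochromatic crossings.
\end{proof}

\section{The Pach--Sharir exponent is not tight}\label{sec:main}

We need the crossing lemma for multigraphs.

\begin{lemma}[Sz\'ekely, \cite{Sz}]\label{szek}
A loopless multigraph with $m$ vertices and edge multiplicities at most $\mu$, drawn with at most $X$ crossings, has $O(\mu m+(\mu m^2X)^{1/3})$ edges.
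\end{lemma}

The following form of Theorem~\ref{PS} is essentially due to Pach and Sharir. We give a short proof that loses a logarithm.

\begin{lemma}\label{sensitive}
Consider $n$ arcs in general position with $X$ crossings, and $m$ disjoint disks. Suppose that each arc meets each disk in a connected set, if at all, and that no two arcs both meet the same $k+1$ disks. Then the number of pairs of an arc and a disk that meet is
\[
O_k\Big(\big(m^{\frac{k+1}{2k+1}}X^{\frac k{2k+1}}+m+n\big)\log 2n\Big).
\]
\end{lemma}

\begin{proof}
Losing a factor $\log 2n$, keep only the disks met by between $M$ and $2M$ arcs, for some $M$. Let $m$ now be their number and $I\ge Mm$ the number of remaining pairs. We may assume that $I\ge4kn$ and that $M$ is large in terms of $k$. Contract the disks to vertices, and join consecutive vertices along each arc.

Call a pair of vertices popular if it is joined by at least $\mu=16M^{1-1/k}$ edges. Each vertex is in at most $M^{1/k}/4$ popular pairs. So at most $mM/4\le I/4$ paths consist of $k$ popular pairs, and each such path lies on at most one arc. The arcs contain at least $I-kn\ge 3I/4$ runs of $k$ consecutive edges. Hence at least $I/(2k)$ edges join unpopular pairs. Since $\mu m\le16IM^{-1/k}$, Lemma~\ref{szek} gives $I^3=O_k(M^{1-1/k}m^2X)$. Substituting $M\le I/m$ finishes the proof.
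\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put a small disk around each point of $P$ and each common point of two curves. Inside each disk, redraw the curves as straight chords in general position. The family stays $k$-intersecting. Apply Theorem~\ref{color} with $\eps=1/4$ and $\tau=n^{1/(4C)}$. We get $O(n^{5/4})$ pieces and $O(n^2\tau^{-7/4})$ monochromatic crossings.

Every incidence is represented by a piece meeting the disk of a point of $P$, and no two pieces meet the same $k+1$ disks. Apply Lemma~\ref{sensitive} to each color and sum, using concavity:
\[
I(P,\C)=O_k\Big(\big((\tau n)^{\frac{k+1}{2k+1}}(n^2\tau^{-7/4})^{\frac k{2k+1}}+n^{5/4}\big)\log n\Big).
\]
The exponent of $\tau$ is $(1-3k/4)/(2k+1)$, which is at most $-1/10$ for $k\ge2$. So we may take $c_k=1/(50C)$.
\end{proof}

\section{Curves that meet at most twice}\label{sec:two}

Lemma~\ref{szek} gives the Szemer\'edi--Trotter bound unless many curves pass through the same two consecutive points. We first bound such configurations for graphs of functions, and then reduce Theorem~\ref{two} to that case.

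\subsection{Webs}

A family of \emph{pseudo-parabolas} is a $2$-intersecting family of graphs of continuous functions on $\mathbb R$, without tangencies. A \emph{$K$-web} consists of such a family, split into classes $\C_1,\dots,\C_K$, and a finite set $S$ of \emph{sites}, subject to the following conditions.
\begin{enumerate}
\item If $g\in\C_a$, $h\in\C_b$ and $a<b$, then $g<h$ near $-\infty$ and near $+\infty$.
\item A site $e$ consists of two points $p_e,p'_e$, with abscissas $x_e<x'_e$, and curves $g_e^a\in\C_a$, $1\le a\le K$, passing through both. We say that $e$ is \emph{on} these curves.
\item Sites on a common curve have disjoint intervals $(x_e,x'_e)$.
\item Distinct points $p_e$ have distinct abscissas.
\end{enumerate}
Thus $g_e^1\le\dots\le g_e^K$ outside $(x_e,x_e')$, and the order is reversed inside. Two sites have at most one curve in common. Let $m(S)$ be the number of distinct points $p_e$.

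\begin{theorem}\label{web}
For every $\eps>0$ there is $K$ such that every $K$-web with $n$ curves satisfies $|S|=O_\eps(m(S)^{1/3+\eps}n)$.
\end{theorem}

The plan is to partition the sites so that the number of points drops by a factor $R^3$, while a typical curve is split into only about $R$ parts. A tree of vertical slabs, and the crossing used in Claim~\ref{cells}(iii) below, also appear in the work of Chan and Zheng \cite{CZ}. Our layers adapt the construction of cuttings from levels \cite{Mat}, and we analyze them by random sampling in the manner of Clarkson and Shor \cite{CS}.

\begin{observation}\label{env}
Among $s$ pseudo-parabolas there are $O(s\log 2s)$ pairs $(g,z)$ such that $z$ is a crossing point on the upper or lower envelope and $g$ passes through $z$.
\end{observation}

\begin{proof}
Visit the crossing points of one envelope from left to right, listing the curves through each. If two curves alternate in the list, then they meet weakly between the abscissas of any two successive terms of the alternation. One common point accounts for at most three such steps, so alternations have length at most $7$. Deleting immediate repetitions removes at most half of the list. What remains is a Davenport--Schinzel sequence of order $6$, which has length $O(s\log2s)$ \cite{SA}.
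\end{proof}

\begin{proof}[Proof of Theorem \ref{web}]
Let $\gamma=1/3+\eps$ and $\delta=\eps/4$, with $\eps$ small. Choose a large power of two $R$, and then $K$ and $C$ large in terms of $R$. Put $J=3\log R$ and $R'=R\log^4R$. Implicit constants depend only on $\eps$.

\medskip\noindent\emph{An extremal web.} For a uniformly random $e\in S$, and with $H$ denoting entropy, put
\[
h(S)=\frac1K\sum_{a=1}^K H(e\mid g_e^a),\qquad \Psi(S)=h(S)-\gamma\log m(S).
\]
Since $h(S)\ge\log(|S|/n)$, it suffices to prove that $\Psi(S)\le C$. Suppose not. Passing to a subset, we may assume that no nonempty subset of $S$ has larger $\Psi$. Let $P=\{p_e:e\in S\}$ and $m=|P|$. As $h(S)\le\log m$, we have $m\ge2^C$.

Let $S'\subset S$ have size $\beta|S|>0$. The indicator of $S'$ has entropy at most $\beta\log(3/\beta)$, and $h(S\setminus S')\le h(S)$ by maximality. Conditioning on this indicator gives
\begin{equation}\label{sub}
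h(S)\le h(S')+\log(3/\beta).
\end{equation}
Suppose that a function $\phi$ splits $S'$ into parts, each with at most $m'$ distinct points $p_e$. By maximality, each part has $h\le h(S)-\gamma\log(m/m')$. The chain rule and \eqref{sub} then give, for uniform $e\in S'$,
\begin{equation}\label{key}
\gamma\log\frac m{m'}\le\log\frac3\beta+\frac1K\sum_{a=1}^KH\big(\phi(e)\mid g_e^a\big).
\end{equation}
We will find $S'$ and $\phi$ violating \eqref{key}.

Let $|g|$ be the number of sites on a curve $g$. These sites share no other curve, so their set has $h\le\frac1K\log m\le\gamma\log m$. By \eqref{sub},
\begin{equation}\label{atom}
|g|\le3\cdot2^{-C}|S|\qquad\text{for every curve }g.
\end{equation}

\medskip\noindent\emph{Windows.} Divide the plane into $R^3=2^J$ vertical slabs of positive width, each with at most $2m/R^3$ points of $P$. These have \emph{level} $J$. Merge consecutive pairs to get slabs of levels $J-1,\dots,0$. A slab is \emph{heavy} for $g$ if it contains $p_e$ for more than $|g|/R'$ sites $e$ on $g$. The \emph{windows} of $g$ are the maximal slabs that are either not heavy or of level $J$. They partition the plane. There are at most $2JR'$ of them, since each has a heavy parent. Let $j_a(e)$ be the level of the window of $g_e^a$ containing $p_e$.

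\medskip\noindent\emph{Tubes.} A point \emph{separates} two curves if it is strictly above exactly one of them. The subsets of $P$ lying strictly above a curve cannot shatter four points, since the two alternating subsets would force three crossings. So the $\eps$-net theorem \cite{HW}, applied to symmetric differences, gives $Q\subset P$ with $|Q|\le R$ and the following property. Any two curves not separated by a point of $Q$ are separated by $O(m\log R/R)$ points of $P$. The \emph{pattern} of a curve is the set of points of $Q$ strictly above it.

Call an index $c<K$ \emph{suitable} for $e$ if $g_e^c$ and $g_e^{c+1}$ have the same pattern, and $j_c(e)\le j_a(e)$ for all but at most $\delta K$ indices $a$. At each abscissa $g_e^a$ is monotone in $a$. So each point of $Q$ separates $g_e^c$ from $g_e^{c+1}$ for at most one $c$. Hence at least $\delta K-R-2\ge\delta K/2$ indices are suitable for $e$.

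By averaging, we can fix $c$, $j$ and $S_1\subset S$ with $|S_1|=\Omega(|S|/\log R)$, such that $c$ is suitable and $j_c(e)=j$ for all $e\in S_1$. A \emph{tube} is the set of curves of $\C_c$ with a given pattern. The tube of a site $e$ is the one containing $g_e^c$.

\begin{claim}\label{chain}
As $e$ runs from left to right over the sites of $S_1$ on a curve $f$, its tube changes at most $3R$ times.
\end{claim}

\begin{proof}
Suppose that $f\in\C_a$ with $a>c$. The case $a\le c$ is symmetric. Let $e,e'$ be sites on $f$ with $x_e<x_{e'}$, and put $u=g_{e'}^{c+1}-g_e^c$. Then $u$ is positive near $\pm\infty$, and
\[
u(x_e)=g^{c+1}_{e'}(x_e)-f(x_e)\le0,\qquad u(x_{e'})=f(x_{e'})-g_e^c(x_{e'})\ge0 .
\]
A negative value to the right of $x_{e'}$ would give three zeros. So $g_e^c\le g_{e'}^{c+1}$ on $[x_{e'},\infty)$. Likewise $g_{e'}^c\le g_e^{c+1}$ on $(-\infty,x_e]$.

For sites of $S_1$, the curves in classes $c$ and $c+1$ have equal patterns. So for $q\in Q$, the indicator that $q$ is above $g_e^c$ is monotone while $p_e$ is to the left of $q$, and is monotone again afterwards. It changes at most three times.
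\end{proof}

\begin{claim}\label{cells}
There are $S'\subset S_1$ with $|S'|\ge|S_1|/2$ and a function $\phi$ on $S'$ such that:
\begin{enumerate}
\item[(i)] each fiber of $\phi$ has at most $2m/R^3$ distinct points $p_e$;
\item[(ii)] $\phi$ takes at most $R^6$ values on the sites of any one curve;
\item[(iii)] if $e,e'\in S'$ are on a common curve outside $\C_c$, have the same tube, and have $p_e,p_{e'}$ in the same slab of level $j$, then $\phi(e)=\phi(e')$.
\end{enumerate}
\end{claim}

\begin{proof}
In this proof, ``slab'' means slab of level $j$. If $j=J$, take $S'=S_1$ and let $\phi(e)$ be the slab containing $p_e$. Now let $j<J$. For $e\in S_1$, the slab containing $p_e$ is then not heavy for $g_e^c$.

For a tube $G$ put $w(G)=\sum_{g\in G}|g|$, so that $\sum_Gw(G)=|S|$. Discard the tubes with $w(G)<|S|/(R2^R)$, losing at most $|S|/R$ sites. On each remaining tube define the probability measure $\nu(g)=|g|/w(G)$. By \eqref{atom}, $\nu(g)\le R^{-3}$.

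Fix such a tube. For a point $z$, let $\lambda(z)$ be the measure of the curves passing strictly below $z$, and let $d(z)=\min(\lambda(z),1-\lambda(z))$. The point $z$ separates two independent random curves with probability at least $d(z)$. Hence
\begin{equation}\label{depth}
\sum_{p\in P}d(p)=O(m\log R/R).
\end{equation}
Define
\[
\psi(\lambda)=\sum_{s=1,2,4,\dots,R}\big(\lambda^s-(1-\lambda)^s\big).
\]
Write $d=\min(\lambda,1-\lambda)$. The term with the largest $s\le\min(R,1/(2d))$ shows that
\begin{equation}\label{slope}
\psi'(\lambda)\ge\frac1{8(d+1/R)} .
\end{equation}

Let $V(g)$ be the total variation of $\psi(\lambda(z))$ as $z$ moves along $g$. We claim that
\begin{equation}\label{var}
\sum_{g\in G}\nu(g)V(g)=O(\log^2R).
\end{equation}
Indeed, draw $g,h_1,\dots,h_s$ independently from $\nu$. Given $g$ and $z\in g$, the numbers $\lambda(z)^s$ and $(1-\lambda(z))^s$ are the probabilities that all, or none, of the $h_i$ pass strictly below $z$. The indicator of either event has variation at most $4s$ along $g$. The $s+1$ curves are distinct except with probability $O(1/R)$. When they are distinct, the variation is at most twice the number of crossing points that $g$ has on their envelopes. By symmetry and Observation~\ref{env}, this number has mean $O(\log R)$. Summing over $s$ gives \eqref{var}.

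For a uniformly random $\theta\in[0,1]$, define the \emph{layer} of $z$ with respect to $G$ as $\lfloor R\psi(\lambda(z))+\theta\rfloor$. There are $O(R\log R)$ layers. Call a site $e\in S_1$ of $G$ \emph{clean} if $g_e^c$ stays in one layer throughout the slab containing $p_e$. The expected number of slabs in which $g$ changes layer is at most $RV(g)$, and a slab contains at most $|g|/R'$ sites of $S_1$ on $g$. By \eqref{var}, we can fix $\theta$ so that, over all remaining tubes,
\[
O\big(|S|R\log^2R/R'\big)=O\big(|S|/\log^2R\big)
\]
sites of $S_1$ are not clean.

For a clean site $e$, let $\phi(e)$ consist of its tube and the slab and layer of $p_e$. Let $m_e$ be the number of points of $P$ in that slab and layer. To bound $\sum m_e$, fix $G$ and $p\in P$. By \eqref{slope}, the values of $\lambda$ in the layer of $p$ lie in an interval of length $O((d(p)+1/R)/R)$. Consider a vertical line in the slab of $p$ that contains no crossing. On it we see that the curves of $G$ staying in this layer throughout the slab have total measure at most that length plus $R^{-3}$. Each such curve $g$ has at most $|g|/R'$ sites of $S_1$ in the slab. Using \eqref{depth},
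\[
\sum_{e\text{ clean}}m_e\le\sum_G\frac{w(G)}{R'}\sum_{p\in P}O\Big(\frac{d(p)+1/R}{R}\Big)=O\Big(\frac{|S|\,m}{R^3\log^3R}\Big).
\]
Let $S'$ consist of the clean sites with $m_e\le m/R^3$. We have discarded $O(|S|/\log^2R)$ sites in all, so $|S'|\ge|S_1|/2$, and (i) holds. Claim~\ref{chain} gives (ii).

For (iii), let $f$ be the common curve, say in a class $a>c$. Then $g_e^c=f\ge g_{e'}^c$ at $x_e$, and $g_{e'}^c=f\ge g_e^c$ at $x_{e'}$. For $a<c$ both inequalities are reversed. In either case $g_e^c$ and $g_{e'}^c$ meet inside the slab. Both sites are clean, so their layers agree.
\end{proof}

Call a pair $(e,a)$ with $e\in S'$ \emph{aligned} if $a\ne c$ and $j_a(e)\ge j$. For each $e$, at most $\delta K+1$ indices are not aligned. Fix $f\in\C_a$ and run over its sites $e$ with $(e,a)$ aligned. Their windows lie inside slabs of level $j$. So by (iii), $\phi$ can change only when the window or the tube changes, which happens at most $2JR'+3R$ times. Conditioning on whether $(e,a)$ is aligned, and using (ii) when it is not, we get
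\[
\frac1K\sum_aH\big(\phi(e)\mid g_e^a\big)\le\log R+O(\log\log R)+6\Big(\delta+\frac1K\Big)\log R .
\]
Now \eqref{key}, with $m'=2m/R^3$ and $\beta=\Omega(1/\log R)$, gives
\[
(1+3\eps)\log R\le\Big(1+\frac{3\eps}2+\frac6K\Big)\log R+O(\log\log R).
\]
This is false for large $R$ and $K$.
\end{proof}

\subsection{From curves to webs}

A grounded family is \emph{left-to-right} if the boundary circle splits into two intervals, each containing one end of every arc. Versions of the next lemma appear in \cite{SH,ANP}.

\begin{lemma}\label{mono}
A left-to-right $2$-intersecting family without tangencies can be redrawn as a family of pseudo-parabolas. The redrawing preserves the incidences with $P$ and their order along each curve, and gives the incident points distinct abscissas.
\end{lemma}

\begin{proof}
Draw the disk as a rectangle and direct the arcs from its left side to its right side. Let $D_g$ be the closed region below $g$. Two arcs cross at most twice, so $D_g\cap D_h$ is connected, and it contains the bottom side. Thus $D_g$ meets any union of other such regions in a connected set. Janiszewski's theorem says that if two compact sets have connected intersection and neither separates two given points, then their union does not separate them. By induction, no union of regions $D_g$ separates two points outside it.

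Suppose that the arrangement has a directed cycle, and take one with minimal interior. An arc passing through the interior would create a smaller directed cycle, so the interior is a face. This face lies on the same side of all arcs on the cycle, say above them. The regions $D_g$ of these arcs then separate it from the top side, a contradiction.

Merge the left ends into a source and the right ends into a sink. Make the points of $P$ on the arcs into vertices, and subdivide parallel edges. We obtain an acyclic plane digraph with one source and one sink, both on the outer face. Such a digraph has a straight-line drawing with the same embedding in which all edges point to the right \cite{DT}. Perturb it to make the abscissas distinct, and replace the ends of the curves by horizontal rays.
\end{proof}

\begin{lemma}\label{reduce}
A $2$-intersecting family of $n$ arcs without tangencies can be cut into $O(n\log n)$ pieces, at points outside $P$, and the pieces can be divided into families with the following properties. Each family is left-to-right or has bounded size. For any two points, the pieces containing both belong to $O(\log^2n)$ families.
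\end{lemma}

\begin{proof}
We recurse on families in which some ends are \emph{free}, every arc has a free end, and the other ends lie on one face. At the start all ends are free. We stop when the number $u$ of free ends is bounded.

For larger $u$, temporarily replace each common point by a small disk in which the arcs are pairwise crossing chords in general position. This drawing has $O(u^2)$ vertices. Miller's theorem \cite{Mil} states that a plane triangulation with $v$ weighted vertices has a simple cycle of length $O(\sqrt v)$ with at most $2/3$ of the weight strictly on either side. Shifting such a cycle slightly gives a closed curve $T$ that crosses the arcs $O(u)$ times and has at most $3u/4$ free ends on either side.

We can push $T$ out of the small disks at no cost. Indeed, suppose that $T$ passes through a disk. Since the chords pairwise cross, one of the two boundary arcs between its entry and exit contains at most one end of each chord. Every chord with an end there was already crossed by this passage, so we reroute along that boundary arc. The curve $T$ may now intersect itself, and we define its two sides by the parity of the winding number. No end changes sides.

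Restore the original drawing. Use Lemma~\ref{path} to join $T$ to the face containing the non-free ends, if there are any. Cut along $T$ and along this path, avoiding $P$. The $O(u)$ pieces without a free end form a grounded family. The other pieces form two disjoint families, one on each side of $T$, and we recurse on these. The depth is $O(\log n)$. So there are $O(n\log n)$ pieces, and each point lies on pieces of $O(\log n)$ families.

In each grounded family, number the ends along the boundary. Group the arcs by the smallest dyadic interval containing both of their ends. Each group is left-to-right. Three arcs from different groups with intervals of equal length have their ends in the cyclic order $aabbcc$. They cannot all contain two points $p$ and $q$. Otherwise their three tails beyond $p$ and their three tails beyond $q$ would form two disjoint connected sets, so three consecutive ends would belong to three different arcs. Hence $p$ and $q$ lie together in at most two groups of each length.
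\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
An \emph{edge} is a subarc between consecutive points of $P$ on a curve. There are at least $I(P,\C)-n$ edges. Apply Lemma~\ref{reduce}, which destroys $O(n\log n)$ of them. Take $K$ from Theorem~\ref{web}, and let $d=\lceil4K/\eps\rceil$ and $b=\lceil n^{2/d}\rceil$.

Redraw each left-to-right family by Lemma~\ref{mono}. Within a family, each curve has a rank at $-\infty$ and a rank at $+\infty$. Write both in base $b$ with $d$ digits. Curves through two common points are in the same order in both ranks. Call a $K$-tuple of such curves \emph{split} if, for each of the two ranks, their expansions agree before some position and are pairwise distinct at that position. The \emph{frame} of the tuple records both positions and the prefixes ending there.

Among any $L^d$ distinct strings of length $d$, some $L$ agree before a position and are pairwise distinct at it. Applying this twice, any $K^{d^2}$ curves through two common points contain a split $K$-tuple. So we can repeatedly remove $K$ edges with the same endpoints whose curves form a split tuple, until each pair of points has fewer than $K^{d^2}$ edges left in each family.

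Regard each removed tuple as a site. The sites from one family with one frame form a $K$-web, whose class $\C_a$ consists of the curves with the $a$-th pair of prefixes. A piece belongs to at most $d^2b^{2K}=O(n^\eps)$ of these webs. By Theorem~\ref{web}, the total number of removed edges is $O(m^{1/3+\eps}n^{1+\eps}\log n)$.

In the original drawing, the remaining edges form a multigraph with multiplicities $O(\log^2n)$ and at most $n^2$ crossings. By Lemma~\ref{szek} it has $O((m+m^{2/3}n^{2/3})\log^2n)$ edges. Adding these bounds and rescaling $\eps$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{lower}}\label{sec:lower}

We modify the grid construction for lines by letting the slope vary slowly from one digit of $x$ to the next. Fix $D\ge2$ and put $q=8^D$. For large $\ell$, let
\[
L=q^\ell,\qquad K=\lceil L^{1/D}\rceil,\qquad Y=DK\ell^D(8q)^\ell=L^{1+2/D+o(1)}.
\]
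Write an integer $0\le x<L$ in base $q$ as $x_1\dots x_\ell$, with the most significant digit first. For $a\in\{1,\dots,Y\}$ and a polynomial $\pi$ of degree less than $D$ with coefficients in $\{1,\dots,K\}$, define
\[
f_{a,\pi}(x)=a+\sum_{i=1}^\ell\pi(i)\,(8q)^{\ell-i}x_i .
\]
All these values lie in $\{1,\dots,2Y\}$.

\begin{lemma}\label{signs}
Let $u$ be the difference of two of these functions with different parameters. The number of integers $x$ with $u(x)u(x+1)\le0$ is at most $q^{O(D\log D)}$.
\end{lemma}

\begin{proof}
Write $u(x)=a+\sum w_ix_i$, where $w_i=\pi(i)(8q)^{\ell-i}$ and $\deg\pi<D$. If $\pi=0$, then $u$ is a nonzero constant. Otherwise call a position $i$ \emph{good} if $\sum_z1/|i-z|\le1/2$, where $z$ runs over the complex roots of $\pi$ with multiplicity. Call it \emph{bad} otherwise.

Roots at distance at least $4D$ contribute at most $1/4$ to this sum. So a bad position $i$ satisfies
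\[
\sum_{z:\,|i-z|<4D}\min\big(1,1/|i-z|\big)\ge1/4 .
\]
Summing over $i$ shows that the number $B$ of bad positions is $O(D\log D)$.

If $i$ is good and $j>i$, then
\[
|\pi(j)|\le|\pi(i)|\prod_z\Big(1+\frac{j-i}{|i-z|}\Big)\le2^{j-i}|\pi(i)| .
\]
Hence $(q-1)\sum_{j>i}|w_j|<|w_i|$. So if $x<x'$ first differ at a good position $i$, then $u(x')-u(x)$ has the sign of $\pi(i)$. This sign is constant on a run of consecutive good positions, since no root is within distance $1$ of a good position.

Split the positions into at most $2B+1$ \emph{stages}: single bad positions, and maximal runs of good ones. A \emph{block} is the set of integers with a given prefix. It is \emph{active} if $u$ takes a nonnegative value and a nonpositive value on it. Each stage divides the current blocks into sub-blocks.

At a bad stage, a block has $q$ sub-blocks. At a run, the values of $u$ on the sub-blocks occupy disjoint intervals in monotone order. So at most one sub-block is active, and at most two pairs $(x,x+1)$ straddling sub-blocks have $u(x)u(x+1)\le0$. It follows that at most $q^B$ blocks are active at the start of any stage. Every pair with $u(x)u(x+1)\le0$ straddles two sub-blocks of an active block at some stage. The number of such pairs is therefore at most $(2B+1)q^{B+1}$.
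\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Extend each $f=f_{a,\pi}$ to $[0,L-1]$ by linear interpolation, and add $\theta_f(x-\lfloor x\rfloor)(\lceil x\rceil-x)$, where the numbers $\theta_f\in(0,1)$ are distinct. On each unit interval, the difference of two curves is a nonzero quadratic polynomial. It has no zero there if its integer values at the two ends have the same strict sign. By Lemma~\ref{signs}, two curves meet at most $2^{O(D^2\log D)}$ times. Given a large $k$, choose $D=\Omega(\sqrt{\log k/\log\log k})$ so that this number is at most $k-1$.

Let $P=\{0,\dots,L-1\}\times\{1,\dots,2Y\}$, and keep $LY$ of the $K^DY\ge LY$ curves. Each contains $L$ points of $P$. Given $n$, take the largest $\ell$ with $2LY\le n$, and add isolated points and curves to reach $n$ of each. Then $n=\Theta_D(LY)=L^{2+2/D+o(1)}$, and
\[
I(P,\C)\ge L^2Y=\Omega_D(nL)=n^{\frac32-\frac1{2D+2}-o(1)} .
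\]
Finally, any $s>k+1$ points include two $(k+1)$-subsets with $k$ common points. These subsets cannot lie on distinct curves, because the family is $(k-1)$-intersecting. So $(*)$ holds.
\end{proof}

\section{Concluding remarks}\label{sec:end}

Let $\gamma_k$ be the infimum of the exponents $\gamma$ such that $n$ points and $n$ simple $k$-intersecting curves always have $O(n^\gamma)$ incidences. We have shown that
\[
\frac32-O\Big(\sqrt{\tfrac{\log\log k}{\log k}}\Big)\le\gamma_k<\frac32-\frac1{4k+2},
\]
the lower bound for large $k$ and the upper bound for all $k\ge2$. The constant $c_k$ in Theorem~\ref{main} is very small, and the rate at which $\gamma_k$ approaches $3/2$ remains open. We also do not know the smallest $k$ with $\gamma_k>4/3$.

Theorem~\ref{two} uses the absence of tangencies to ensure that two curves meeting twice are in the same order at both ends. If two curves may touch once and also cross once, we have only the bound of Theorem~\ref{main}.

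For $k=1$ the exponent $4/3$ is attained, so a hypothesis such as $(*)$ is necessary for any improvement. Whether $(*)$ then gives a polynomial gain is a question of Suk and Zhou that our methods do not answer, even for lines.

\begin{thebibliography}{99}

\bibitem{ANP} P. K. Agarwal, E. Nevo, J. Pach, R. Pinchasi, M. Sharir, S. Smorodinsky, Lenses in arrangements of pseudo-circles and their applications, \emph{J. ACM} 51 (2004), 139--186.

\bibitem{AS} B. Aronov, M. Sharir, Cutting circles into pseudo-segments and improved bounds for incidences, \emph{Discrete Comput. Geom.} 28 (2002), 475--490.

\bibitem{CZ} T. M. Chan, D. W. Zheng, Cutting circles and parabolas into fewer pseudosegments, arXiv:2612.08300.

\bibitem{CS} K. L. Clarkson, P. W. Shor, Applications of random sampling in computational geometry, II, \emph{Discrete Comput. Geom.} 4 (1989), 387--421.

\bibitem{DT} G. Di Battista, R. Tamassia, Algorithms for plane representations of acyclic digraphs, \emph{Theoret. Comput. Sci.} 61 (1988), 175--198.

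\bibitem{HW} D. Haussler, E. Welzl, $\eps$-nets and simplex range queries, \emph{Discrete Comput. Geom.} 2 (1987), 127--151.

\bibitem{JJMT} B. Janzer, O. Janzer, A. Methuku, G. Tardos, Tight bounds for intersection-reverse sequences, edge-ordered graphs, and applications, \emph{J. London Math. Soc.} 112 (2025), e70324.

\bibitem{KP} B. Keszegh, D. P\'alv\"olgyi, The number of tangencies between two families of curves, \emph{Combinatorica} 43 (2023); arXiv:2111.08787.

\bibitem{KMS} P. N. Klein, S. Mozes, C. Sommer, Structured recursive separator decompositions for planar graphs in linear time, \emph{Proc. STOC} 2013; arXiv:1208.2223.

\bibitem{MT} A. Marcus, G. Tardos, Intersection reverse sequences and geometric applications, \emph{J. Combin. Theory Ser. A} 113 (2006), 675--691.

\bibitem{Mat} J. Matou\v{s}ek, Construction of $\eps$-nets, \emph{Discrete Comput. Geom.} 5 (1990), 427--448.

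\bibitem{Mil} G. L. Miller, Finding small simple cycle separators for 2-connected planar graphs, \emph{J. Comput. System Sci.} 32 (1986), 265--279.

\bibitem{PS} J. Pach, M. Sharir, On the number of incidences between points and curves, \emph{Combin. Probab. Comput.} 7 (1998), 121--127.

\bibitem{SA} M. Sharir, P. K. Agarwal, \emph{Davenport--Schinzel Sequences and Their Geometric Applications}, Cambridge University Press, 1995.

\bibitem{ShZ} M. Sharir, J. Zahl, Cutting algebraic curves into pseudo-segments and applications, \emph{J. Combin. Theory Ser. A} 150 (2017), 1--35.

\bibitem{SH} J. Snoeyink, J. Hershberger, Sweeping arrangements of curves, \emph{DIMACS Ser. Discrete Math. Theoret. Comput. Sci.} 6 (1991), 309--349.

\bibitem{Sol} J. Solymosi, Dense arrangements are locally very dense I, \emph{SIAM J. Discrete Math.} 20 (2006), 623--627.

\bibitem{SZe} A. Suk, J. Zeng, A positive fraction Erd\H{o}s--Szekeres theorem and its applications, \emph{Discrete Comput. Geom.} 71 (2024); arXiv:2112.01750.

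\bibitem{SZ1} A. Suk, S. Zhou, Extremal structure in dense arrangements of $k$-intersecting curves, arXiv:2605.20705.

\bibitem{SZ2} A. Suk, S. Zhou, Planar $r$-divisions with boundary control and applications, arXiv:2612.07619.

\bibitem{Sz} L. A. Sz\'ekely, Crossing numbers and hard Erd\H{o}s problems in discrete geometry, \emph{Combin. Probab. Comput.} 6 (1997), 353--358.

\bibitem{ST} E. Szemer\'edi, W. T. Trotter, Extremal problems in discrete geometry, \emph{Combinatorica} 3 (1983), 381--392.

\end{thebibliography}

\end{document}
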